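\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sI}{\mathsf I}
\newcommand{\sP}{\mathsf P}
\newcommand{\bn}{\mathbf n}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\abs}[1]{\left\vert#1\right\vert}

\begin{document}
\title[Almost everywhere regularity of geodesics]{The almost everywhere regularity\\ of geodesics in Carnot groups}
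\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the regularity of sub-Riemannian geodesics outside sets of small measure. Every $C^{1,\alpha}$ curve in $\R^n$, however small $\alpha>0$ is, coincides outside a set of arbitrarily small measure with a linear image of a geodesic in a Carnot group. Together with the $L^p$-H\"older estimate of Lokutsievskiy and Zelikin, this characterizes the curves that have the Lusin property with respect to geodesics. As a consequence, there is no almost everywhere second-order theory: a Carnot geodesic need not be $C^2$-rectifiable, and its velocity can fail to be approximately differentiable on a set of almost full measure. Minimality is proved by showing that every competitor is forced to carry out a recursive certification of its own length.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
A geodesic of a sub-Riemannian manifold is an isometric embedding of an interval. Normal geodesics solve a Hamiltonian system and are smooth, whereas abnormal ones are now known to have singularities. These examples leave room for a partial regularity theory, in which a geodesic would be smooth, or would at least have a second derivative in some sense, at almost every time.

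We show that there is no such theory, and we identify the regularity that does hold almost everywhere.

\begin{theorem}\label{thm:main}
For a map $c:[0,1]\to\R^n$ the following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item For every $\eps>0$ there are a Carnot group $G$, a geodesic $\gamma:[0,1]\to G$ and a homomorphism $\pi:G\to\R^n$ such that $\pi\circ\gamma=c$ outside a set of measure less than $\eps$.
\item For every $\eps>0$ there are a sub-Riemannian manifold $M$, a geodesic $\gamma:[0,1]\to M$ and a smooth map $\pi:M\to\R^n$ such that $\pi\circ\gamma=c$ outside a set of measure less than $\eps$.
\item For every $\eps>0$ there are $\alpha>0$ and a curve of class $C^{1,\alpha}$ that coincides with $c$ outside a set of measure less than $\eps$.
\end{enumerate}
\end{theorem}

Here distributions are smooth, bracket generating and of constant rank, and Carnot groups are sub-Riemannian. The new part of the theorem is that (iii) implies (i).

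Let us recall what is known in general. Geodesics have no corners \cite{HL16}, and at each time one of their tangents is a line \cite{MPV}. Hakavuori and Le Donne proved that in step $s$ every $s$ times iterated tangent is a line, and their proof gives a power-law estimate for the geodesic modulo the last layer \cite{HL23}. Lokutsievskiy and Zelikin proved that the velocity is always $L^p$-H\"older continuous \cite{LZ}. Le Donne and Lokutsievskiy improved the exponent and bounded the dimension of the non-differentiability set \cite{LL}. In analytic structures, Sussmann proved that geodesics are analytic on an open dense set of times \cite{Sus}.

In the other direction, the first non-smooth geodesic was found in \cite{CJM}, and interior singularities in \cite{RSS}. Cavallucci, Le Donne and Nicolussi Golo constructed Carnot geodesics with finitely many singular times and with arbitrarily small H\"older exponents at those times \cite{CLN1,CLN2}. Wang and Zelenko found a geodesic with discontinuous velocity in a smooth structure \cite{WZ}, and a non-differentiable one is announced in \cite{LL}. To our knowledge, all examples in the literature are smooth outside a null set of times.

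There is a reason why roughness on a set of positive measure is of a different nature. The usual way to make a curve minimizing is to confine it to a variety that determines its direction. But the coordinates of a geodesic are Lipschitz functions of arclength, so a direction that depends algebraically on the position is approximately differentiable almost everywhere. In our examples the direction is not determined by the position.

\subsection{Statement of the results}
Denote by $\F_{r,s}$ the free Carnot group of rank $r$ and step $s$. One group serves for all curves of a given H\"older class.

\begin{theorem}[Universality of geodesics]\label{thm:universal}
Let $n\ge1$, $\alpha\in(0,1]$ and $\eps>0$. There are integers $r=r(n,\alpha)$ and $s=s(n,\alpha,\eps)$ and a homomorphism $\pi:\F_{r,s}\to\R^n$ with the following property. For every $c:[0,1]\to\R^n$ with $\|c\|_{C^{1,\alpha}}\le1$, there is a geodesic $\gamma:[0,1]\to\F_{r,s}$ of class $C^1$ such that $\pi\circ\gamma=c$ outside a set of measure less than $\eps$.
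\end{theorem}

The \emph{control} of a horizontal curve in a Carnot group is the velocity of its projection to the abelianization.

\begin{corollary}[Failure of partial regularity]\label{cor:rough}
For every $\alpha\in(0,1]$ and $\eps>0$ there are a $C^1$ geodesic $\gamma:[0,1]\to G$ in a Carnot group and a compact set $F\subset[0,1]$ with $\abs F>1-\eps$ such that:
\begin{enumerate}[label=(\alph*)]
\item the control of $\gamma$ is not $\alpha$-H\"older on any subset of $F$ of positive measure;
\item the control is approximately differentiable at almost no point of $F$;
\item for every embedded $C^{1,\alpha}$ curve $\Sigma\subset G$, the set $F\cap\gamma^{-1}(\Sigma)$ is null.
\end{enumerate}
\end{corollary}

Thus Carnot geodesics cannot in general be covered, up to null sets, by countably many $C^2$ curves. Nor do they satisfy any smooth equation $\ddot\gamma=\Phi(\gamma,\dot\gamma)$ almost everywhere, even in the approximate sense. All tangents of these geodesics are lines, so the phenomenon is invisible to blowups. The corollary also shows that Sussmann's open dense set can have arbitrarily small measure; in particular the countability of its complement, asserted in the preprint \cite{Pre}, cannot hold.

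We outline the proof of Theorem~\ref{thm:universal}. The geodesic follows $c$ on a Cantor set, and in the gaps it performs small explicit motions that we call pulses. All of its velocities lie on a cone on which the norm is linear, so its length can be read from its endpoints. Each pulse reads and rewrites a continued fraction stored in one coordinate. This continued fraction is a stack of claims that certain chords are almost tangent to the cone, and a claim can be removed only by splitting it into claims about shorter chords. The admissible pulses are described by a single polynomial identity.

Now consider a competitor that fails to move forward on a set of measure $\beta$. This costs it length comparable to $\beta$. We show that it satisfies the polynomial identity up to any prescribed power of $\beta$, outside a set of measure slightly larger than $\beta$. It must then execute the whole recursion wherever that set is sparse, and so it saves only $o(\beta)$.

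Squared constraints go back to Liu and Sussmann \cite{LS}. Their combination with iterated primitives and a peak estimate is taken from \cite{CLN2}; Proposition~\ref{prop:propagation} iterates that idea to obtain a pointwise bound of arbitrary order. The cone is the one used for Pythagorean-hodograph curves \cite{FS}. Storing a stack in the digits of a real number is a classical device of analog computation, see for instance \cite{Moo}. We have not tried to optimize the rank or the step, which are very large.

\subsection{Organization of the paper}
Section~\ref{sec:prelim} contains two general estimates for competitors. In Section~\ref{sec:machine} we define the recursion and the pulses. In Section~\ref{sec:curve} we construct the curve, and in Section~\ref{sec:minimal} we prove that it is a geodesic, which gives Theorem~\ref{thm:universal}. In Section~\ref{sec:sharp} we deduce Theorem~\ref{thm:main} and Corollary~\ref{cor:rough}, and we show that the dependence of the group on $\eps$ and $\alpha$ cannot be removed.

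\section{Preliminaries: chords and propagation of identities}\label{sec:prelim}
Horizontal curves in $\F_{r,s}$ are the lifts of curves in $\R^r$, and have the same length. Two lifts with the same initial point have the same final point if and only if the two curves have the same iterated integrals of order at most $s$. A product of iterated integrals is a linear combination of iterated integrals. See \cite[Chapters 2 and 7]{FV} for these facts.

We write points of $\R^r$ as $x=(t,u,e)\in\R\times\R^{r-2}\times\R$ and call $t$ the \emph{time}. In this section $x:[0,L]\to\R^r$ is a curve parametrized by arclength $\sigma$, with $L\le2$. We extend it to $\R$ with velocity $(1,0,0)$, and we set
\[\cB:=\{\sigma:\dot t(\sigma)<1/2\}.\]
For $\sigma\le\sigma'$ we have
\begin{equation}\label{eq:forward}
t(\sigma')-t(\sigma)\ge\tfrac12(\sigma'-\sigma)-\tfrac32\abs{\cB\cap[\sigma,\sigma']}.
\end{equation}
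A \emph{register of order $k$} along $x$ consists of Lipschitz functions $R=R^{(0)},\dots,R^{(k-1)}$ of $\sigma$ with $dR^{(i)}=R^{(i+1)}dt$ for $i<k-1$. Repeated integration gives, with no monotonicity assumption on $t$,
\begin{equation}\label{eq:taylor}
\Big|R(\sigma')-\sum_{i<k}R^{(i)}(\sigma)\frac{(t(\sigma')-t(\sigma))^i}{i!}\Big|\le\Lip(R^{(k-1)})\abs{\sigma'-\sigma}^k.
\end{equation}

\subsection{The gain along a chord}
For $v\in\R^{r-2}$ put $\bn(v):=(1,v,\abs v^2/2)$. Then $\abs{\bn(v)}=1+\abs v^2/2$. Hence a curve parametrized by time with $\dot e=\abs{\dot u}^2/2$ has length equal to the increment of $t+e$. We compare other curves with these by means of the \emph{gain}
\[g(\sigma,\sigma'):=\big[t+e\big]_\sigma^{\sigma'}-(\sigma'-\sigma)+\tfrac18\abs{\cB\cap[\sigma,\sigma']},\qquad\sigma\le\sigma',\]
which is additive over consecutive intervals.

\begin{lemma}\label{lem:chord}
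If $\abs v\le1/2$ and $\sigma\le\sigma'$, then
\[g(\sigma,\sigma')\le3\dist\big(x(\sigma')-x(\sigma),\R\bn(v)\big).\]
The same holds if on the right one coordinate of $u$ is replaced by its absolute value.
\end{lemma}
\begin{proof}
The vector $\bn=\bn(v)$ makes an angle less than $\pi/6$ with the time axis. On $\cB$ the velocity makes an angle greater than $\pi/3$ with it. Therefore
\begin{equation}\label{eq:cone}
\langle\bn/\abs{\bn},\dot x\rangle\le1-\tfrac18\mathbf 1_{\cB}\quad\text{almost everywhere}.
\end{equation}
So $g$ is at most the increment of the linear function $t+e-\langle\bn/\abs\bn,x\rangle$, which vanishes on $\bn$ and has norm at most $3$. Taking the absolute value of a coordinate of $u$ changes neither the speed nor $g$.
\end{proof}

\subsection{Polynomial identities along competitors}
\begin{lemma}\label{lem:peak}
For each $j\ge0$ there are constants $L_j,C_j$ with the following property. Let $R$ be a compactly supported register of order $j+1$. Suppose that the $L_jb$-neighborhood of its support meets $\cB$ in measure at most $b$, where $b>0$. Then
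\[\sup R^2\le C_j\Lip(R^{(j)})^2\,b^{2j+2}+\frac1b\abs{\int_\R R^2\,dt}.\]
\end{lemma}
\begin{proof}
Let $S=\sup\abs R=\abs{R(\sigma_1)}$. We have $\int R^2dt\ge\frac12\int R^2d\sigma-\frac32bS^2$. If $L_j\ge6$, then by \eqref{eq:forward} the time increases by at least $L_jb/4$ over $U=[\sigma_1,\sigma_1+L_jb]$. By \eqref{eq:taylor}, on $U$ the function $R$ differs by at most $\Lip(R^{(j)})(L_jb)^{j+1}$ from $\Pi(t)$, where $\Pi$ is a polynomial of degree at most $j$ with $\abs{\Pi(t(\sigma_1))}=S$. Since $\abs{\dot t}\le1$ and norms on polynomials of degree at most $j$ are equivalent,
\[\int_U\Pi(t)^2d\sigma\ge c_jL_jbS^2\]
with $c_j>0$ depending only on $j$. Choosing $L_j\ge10/c_j$ gives $\int R^2d\sigma\ge5bS^2-C_j\Lip(R^{(j)})^2b^{2j+3}$, and the claim follows.
\end{proof}

Let $P$ be a linear combination of $1$ and of iterated integrals. Evaluating it on $x|_{[0,\sigma]}$ gives a function $P(\sigma)$.

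\begin{proposition}[Propagation of identities]\label{prop:propagation}
For every $A>0$ there are $s$ and $C$, depending only on $A$, $r$ and bounds for the order and the coefficients of $P$, with the following property.

Suppose that $P$ vanishes identically along a curve $x^*$, and that $x$ and $x^*$ have the same iterated integrals of order at most $s$. If $\sigma_0\in[0,L]$ and $\rho>0$ satisfy
\begin{equation}\label{eq:density}
\abs{\cB\cap[\sigma_0-H,\sigma_0+H]}\le\rho H\qquad\text{for all }H>0,
\end{equation}
then $\abs{P(\sigma_0)}\le C\rho^A$.
\end{proposition}
\begin{proof}
We may assume that $\rho$ is small. Put $\sI Q:=\int_0^\sigma Q\,dt$, and consider the smallest family of functionals that contains $P$ and is closed under $Q\mapsto Q^2$ and $Q\mapsto\sI Q$. All its members vanish along $x^*$. Only finitely many of them will be used. We take $s$ so large that these vanish at both ends of $x$, and we extend them by zero to $\R$.

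We prove by induction on $a=0,1,2,\dots$ that for every member $Q$ and every $j\ge0$,
\begin{equation}\label{eq:tower}
\abs{\sI^jQ(\sigma)}\le C\rho^{(j+1)(a+1)/2}\qquad\text{whenever }\abs{\sigma-\sigma_0}\le\rho^{a/2}.
\end{equation}
The proposition is the case $Q=P$, $j=0$, $a\ge2A$.

For $a=0$, apply Lemma~\ref{lem:peak} to $R=\sI^jQ$ with $b=2\rho\ge\abs\cB$. The integral there is the final value of $\sI(R^2)$, which is zero.

Assume \eqref{eq:tower} for $a$, and put $H=\rho^{a/2}$. Fix a smooth function $\vartheta$ supported in $[-1/4,1/4]$ and equal to $1$ on $[-1/8,1/8]$, and set
\[R:=\vartheta\Big(\frac{t-t(\sigma_0)}H\Big)\,\sI^jQ.\]
By \eqref{eq:forward} and \eqref{eq:density}, the cutoff vanishes for $\abs{\sigma-\sigma_0}\ge H$. By the inductive assumption $\abs{\sI^lQ}\le CH^{l+1}$ on its support for $l\le j$. The Leibniz rule then shows that $R$ is a register of order $j+1$ with $\Lip(R^{(j)})\le C$. Integrating by parts $j'$ times, and applying the inductive assumption to $\sI^{j'}\big((\sI^jQ)^2\big)$, we get
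\[\abs{\int R^2dt}\le CH^{1-j'}\rho^{(j'+1)(a+1)/2}\le C\rho^{j'/2}.\]
Take $b=2\rho H$ and $j'\ge(a+2)(2j+3)$. Lemma~\ref{lem:peak} gives $\sup\abs R\le C(\rho H)^{j+1}$. The cutoff equals $1$ for $\abs{\sigma-\sigma_0}\le\rho^{1/2}H$, so \eqref{eq:tower} holds for $a+1$.
\end{proof}

\section{Tasks, moves and pulses}\label{sec:machine}
Fix $n$ and $\alpha$, and set
\[\frac1\kappa:=\Big\lceil\frac4\alpha\Big\rceil,\quad B:=\frac{100}\kappa,\quad\Lambda:=(16n+27)B,\quad h:=2\Lambda+1,\quad K:=\frac{B(h+1)}2.\]
Note that $\Lambda/K\le1/B$. Three more integers $C_0$, $k$ and $N_0$ will be chosen, in this order. The first two depend only on $n$ and $\alpha$, as do all constants denoted by $C$ or implied in $O(\cdot)$. The integer $N_0$ is assumed to be as large as needed.

\subsection{Tasks and moves}
A \emph{mark} is a point $X=(t,y,e,v)\in[-1,1]^{2n+2}$, where $y,v\in\R^n$ and $\abs v\le1/4$. We think of it as a point $(t,y,e)$ together with a slope $v$. A pair of marks $(X,X')$ is \emph{flat} if its \emph{duration} $\ell=t'-t$ is positive and
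\[\abs{v'-v}\le\ell^\kappa,\qquad\abs{y'-y-\ell v}\le\ell^{1+\kappa},\qquad\abs{e'-e-\ell\abs v^2/2}\le\ell^{1+\kappa}.\]
Suppose that the $4n+4$ coordinates of $(X,X')$ are $d_iN^{-3B}-1$, with integers $d_0,\dots,d_{4n+3}$ and $N\ge N_0$. An \emph{$N$-code} of the pair is an integer $b$ such that
\[N^\Lambda\le b<2N^\Lambda\qquad\text{and}\qquad b\equiv N^{10B}\sum_id_iN^{4Bi}\pmod{N^{\Lambda-B}}.\]
An $N$-code is a multiple of $N^{10B}$, and it determines the pair.

A \emph{word} is a nonempty finite sequence $J=(b_1,\dots,b_j)$ of positive integers. Its \emph{value} is the continued fraction $\mu(J)=[0;b_1,\dots,b_j]=p/q$. We write $q_J=q$ and
\[N(J):=\lfloor q_J^{1/K}\rfloor.\]
If $p'/q'$ is the previous convergent, then $0<q'\le q$, and for real $\xi\ge1$
\begin{equation}\label{eq:cf}
\mu(J,\xi)=\frac{p\xi+p'}{q\xi+q'},\qquad\abs{\partial_\xi\mu(J,\xi)}=\frac1{(q\xi+q')^2}.
\end{equation}
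A rational number in $(0,1)$ is the value of exactly one word whose last letter is at least $2$.

\begin{definition}
A \emph{task} is a word $J=(S,b)$, where $N(S)\ge N_0$ and $b$ is an $N(S)$-code of a pair of marks $(X^-_J,X^+_J)$ of positive duration. We denote by $I_J=[t^-_J,t^+_J]$ its time interval, and we put $J^+:=(S,b+1)$.

Let $N=N(J)$. A \emph{child} of $J$ is a task $J_1=(J,b_1)$ whose pair is flat and which satisfies $I_{J_1}\subset I_J$ and $N^{1-B}\le\abs{I_{J_1}}\le4N^{1-B}$.

A \emph{move of $J$} is one of the following transitions from a source word to a target word, where $J_1$ and $J_2$ are children of $J$:
\[\begin{array}{lll}
\text{opening:}&J\to J_1,&\text{with marks }(X^-_J,X^-_{J_1});\\
\text{passing:}&J_1^+\to J_2,&\text{with marks }(X^+_{J_1},X^-_{J_2});\\
\text{closing:}&J_1^+\to J^+,&\text{with marks }(X^+_{J_1},X^+_J).
\end{array}\]
The pair of marks is required to be flat, with duration in $[N^{-B},2N^{-B}]$. The \emph{data} of the move are its marks $X,X'$ and the values $\mu,\mu'$ of its source and target.
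\end{definition}

The word $J$ stands for a pending claim, and $J^+$ for the same claim once it has been checked. Since $\mu(J^+)=\mu(J,1)$, the values in a move of $J$ lie between $\mu(J)$ and $\mu(J^+)$. Hence $\abs{\mu'-\mu}\le q_J^{-2}\le N^{-2K}$. For a task $J=(S,b)$ we also have
\begin{equation}\label{eq:growth}
\tfrac12N(S)^{1+\Lambda/K}\le N(J)\le4N(S)^{1+\Lambda/K}.
\end{equation}

The next lemma says that an approximate value determines what the next large move can be. For a task $J$ with $N=N(J)$ and $q=q_J$, put
\[M(J):=\tfrac14(N^\Lambda q)^{1/K},\qquad\tau(J):=N^{5B-2\Lambda}q^{-2}.\]
Then $N/4\le M(J)\le N^{1+1/B}$.

\begin{lemma}\label{lem:separation}
Let $J$ be a task. Consider a move of a task $J^*$ with $N(J^*)\le2M(J)$, and let $\mu$ be the value of its source.
\begin{enumerate}[label=(\alph*)]
\item If $\abs{\mu-\mu(J)}\le\tau(J)$, then it is an opening move of $J$.
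\item If $\abs{\mu-\mu(J_1)}\le\tau(J)$ for a child $J_1$ of $J$, then it is a move of $J$ with source $J_1^+$.
\end{enumerate}
\end{lemma}
\begin{proof}
The assumption gives $q_{J^*}<N^\Lambda q/2$. The source is either $J^*$ or $(J^*,b^*+1)$, where $b^*$ is an $N(J^*)$-code. In both cases its last letter is at least $2$. We use the following observation.

Suppose that the source begins with $(J',b')$, where $q_{J'}=q$ and $b'\ge N^\Lambda/2$. Then $(J',b')$ is not an initial part of $J^*$, because its denominator is too large. So $J^*=J'$, and $b'-1$ is an $N$-code.

For (b), let $J_1=(J,b_1)$. By \eqref{eq:cf} we have $\mu=\mu(J,\xi)$ with $\abs{\xi-b_1}\le16N^{5B}$. So the source begins with $(J,\lfloor\xi\rfloor)$. By the observation, $J^*=J$ and $\lfloor\xi\rfloor-1$ is an $N$-code. Codes are multiples of $N^{10B}$, so this code is $b_1$.

For (a), write $J=(S,b)$. Suppose first that $\mu=\mu(J)$. Then the source is $J$. It is not of the form $(S,b^*+1)$, since $b$ and $b^*$ would both be multiples of $N(S)^{10B}$. So $J^*=J$ and the move is an opening.

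Suppose now that $\mu\ne\mu(J)$. The words $J$ and $(S,b-1,1)$ have the same value and denominator, and their extensions cover the two sides of $\mu(J)$. So $\mu=\mu(J',\xi)$, where $J'$ is one of these two words and $\xi\ge N^{2\Lambda-5B}/2$. By the observation, $\lfloor\xi\rfloor\le2N^\Lambda$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:arithmetic}
There are an integer $D$, a set $\cA\subset\R^{D+1}$, and rational functions $X,X',\mu,\mu'$ of $a=(a_0,\dots,a_D)$ with denominators at least $1$ on $\cA$, such that:
\begin{enumerate}[label=(\alph*)]
\item $\cA$ is a finite union of sets defined by finitely many inequalities $F\ge0$ with $F\in\Z[a]$;
\item for $a\in\cA$, writing $N=a_0$, we have $N\ge N_0$ and $0\le a_j\le N$; the pair $(X,X')$ is a flat pair of marks of duration in $[N^{-B},2N^{-B}]$; and $\abs\mu\le1$, $\abs{\mu'-\mu}\le N^{-2K}$;
\item the values of $(N,X,X',\mu,\mu')$ at the integer points of $\cA$ are exactly the tuples formed by $N(J)$ and the data of a move of a task $J$.
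\end{enumerate}
The number $N_0$ enters only through constant terms of the inequalities.
\end{lemma}
\begin{proof}
Describe a move of $J=(S,b)$ by the following integers:
\begin{itemize}
\item the last two convergents $p/q$ and $p'/q'$ of $S$, and the numbers $N(S)$ and $N=N(J)$;
\item the codes of $J$ and of the children involved, their digits $d_i$, and the quotients in the congruences;
\item a numerator and a positive denominator for each coordinate of the data.
\end{itemize}
The number of these integers is fixed, and each is bounded by a fixed power of $N$. For $q\ge3$, the quadruples $(p,q,p',q')$ that come from words are exactly those with $0<p<q$, $0<q'<q$ and $pq'-p'q=\pm1$. All other conditions in the definition of a move are polynomial equations and inequalities with integer coefficients; for flatness we use that $1/\kappa$ is an integer. The three kinds of moves and the sign $\pm1$ give a finite union.

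Write each of the integers as a difference of two sums $\sum_ia_{j(i)}N^i$, with a fixed number of new variables $a_j\in[0,N]$. Finally, add the inequalities in (b) and require the denominators to be at least $1$. These conditions hold for every move.
\end{proof}

\subsection{Pulses}
We add to $a\in\cA$ a real parameter $\varsigma$ subject to
\[N^{-B}\le\varsigma\le\ell^\kappa,\]
where $\ell$ is the duration of $(X,X')$. We also add one slack variable for each inequality, replacing $F\ge0$ by $F=z_i^2$; in each member of the union, unused slack variables are set to zero. This gives a real algebraic set $\cZ_0$ of parameters $z=(a,\varsigma,\dots)$, on which $\abs z$ is bounded by a fixed power of $N$.

Let $k$ be a large multiple of $2B\,h!$, and put $\bar k:=(1+2/B)k$. Let $\varphi_0$ be the polynomial with $\varphi_0(0)=0$, $\varphi_0(1)=1$ and $\varphi_0'(\theta)$ proportional to $\theta^{k+1}(1-\theta)^{k+1}$. Define $C^{k+1}$ functions $\psi$ and $\varphi$ on $[0,1]$ by their values on the three thirds:
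\[\psi=\varphi_0(3\theta),\ 1,\ \varphi_0(3-3\theta);\qquad\varphi=0,\ \varphi_0(3\theta-1),\ 1.\]

A \emph{state} is a point of the Euclidean space with coordinates
\[t,\ y,\ e,\ w,\ Z;\qquad m^{(i)}\quad(0\le i<h);\qquad\chi^{(i)},\ Y^{(i)},\ V^{(i)}\quad(0\le i<k).\]
Here $y\in\R^n$, each $Y^{(i)}$ lies in the same space as $z$, each $V^{(i)}\in\mathbb C^{D+1}$, and the other coordinates are real. The \emph{position} of a state is $x=(t,u,e)$, where
\[u=(y,w,Z,m^{(h-1)},\chi^{(k-1)},Y^{(k-1)},V^{(k-1)}).\]
This defines the rank $r$. A curve of positions and an initial state determine a curve of states, in which $m,\chi,Y,V$ are registers. We call $m=m^{(0)}$ the \emph{memory}. The coordinates other than $t,y,e,w,m$ are called \emph{auxiliary}.

\begin{definition}
Let $z\in\cZ_0$, with data $X=(t_0,y_0,e_0,v_0)$, $X'=(t_1,y_1,e_1,v_1)$, $\mu$ and $\mu'$. Let $\zeta=(\zeta_0,\dots,\zeta_D)$ be unit complex numbers. Put $\theta=(t-t_0)/\ell$. The \emph{pulse} $(z,\zeta)$ is the following curve of states on $[t_0,t_1]$, where superscripts denote derivatives in $t$.

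The function $y$ is the cubic with values $y_0,y_1$ and derivatives $v_0,v_1$ at the ends, and
\begin{gather*}
\chi=N^{-B\bar k}\psi(\theta),\qquad Y=\chi z,\qquad V_j=\zeta_j\,\chi\,e^{2\pi\mathrm ia_j\varphi(\theta)},\\
m=\mu+(\mu'-\mu)\varphi(\theta),\qquad Z=\frac1\chi\sum_{i=1}^{h-1}\big(m^{(i)}\big)^{\bar k/(h-i)},\\
w=\varsigma\ell\,\big[(\theta-\tfrac{l-1}3)(\tfrac l3-\theta)\big]^{5/2}\ \text{ on the $l$-th third},\qquad e=e_0+\frac12\int_{t_0}^t\abs{\dot u}^2.
\end{gather*}
\end{definition}

The exponents $\bar k/(h-i)$ are even integers, and $Z=0$ on the outer thirds. On each third, $\abs{\dot u}^2$ is a polynomial in $t$ that does not depend on $\zeta$ and whose coefficients are rational in $z$. Hence
\[\cZ:=\{z\in\cZ_0:e(t_1)=e_1\}\]
is a real algebraic set. From now on pulses have parameters in $\cZ$, unless otherwise stated.

The coordinates have the following purposes. The register $Y$ displays the parameters. The register $V$ will test that $a$ is an integer point. The coordinate $Z$ prevents the memory from changing when $\chi$ is small. The coordinate $w$ absorbs the excess of $e_1-e_0$, and its square root keeps $\theta$ in the correct range.

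\begin{lemma}\label{lem:pulse}
There is $C_0\ge h$, independent of $k$ and $N_0$, such that the following holds if $k\ge20BC_0$ and $N_0$ is large. For every pulse with parameter in $\cZ_0$:
\begin{enumerate}[label=(\alph*)]
\item The auxiliary coordinates are $O(\ell^2)$, their first derivatives are $O(\ell)$, and their second derivatives are $O(1)$. At $t_0$ and $t_1$, these coordinates and $w$ vanish together with their first derivatives.
\item We have $\abs{\dot u}\le1/2$ and $\abs{\ddot u}\le C\ell^{\kappa-1}$. In particular, the velocity $\bn(\dot u)$ is $\kappa$-H\"older with constant $C$.
\item If $\Delta$ is the distance from $t$ to $\{t_0,t_1\}$, then
\[C^{-1}N^{-2k}\Delta^{k+2}\le\chi\le CN^{-2k}\Delta^k,\qquad\abs{\dot\chi}\le C\chi/\Delta.\]
\item We have $\abs z\le N^{C_0}$. If $(z,\zeta)$ is changed by $\lambda\le N^{-C_0}$, then the following change by at most $N^{C_0}\lambda$: the polynomials defining $\cA$, the data, and, at a fixed time, the position, the memory and the numbers $e^{2\pi\mathrm ia_j\varphi(\theta)}$.
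\end{enumerate}
\end{lemma}
\begin{proof}
Each derivative in $t$ costs a factor $CN^B$, or $CN^{B+1}$ in the case of $V$. For $i\le k+1$ this gives
\[\abs{\chi^{(i)}}+\abs{V^{(i)}}\le CN^{B+1-k},\qquad\abs{Y^{(i)}}\le C\abs zN^{B-2k}.\]
Since $2K=B(h+1)$, we have $\abs{m^{(i)}}\le CN^{-B(h+1-i)}$ for $1\le i\le h+1$. Hence the $i$-th derivative of $Z$ is $O(N^{Bi-B\bar k/h})$ for $i\le2$. This proves (a).

For (b), use in addition the flatness of $(X,X')$ and the bound $\varsigma\le\ell^\kappa$. Statement (c) holds because $\psi$ vanishes to order exactly $k+2$ at $0$ and $1$.

For (d), the data are fixed rational functions with denominators at least $1$. So their derivatives in $z$, and those of $\theta$, are bounded near $z$ by a power of $N$ that is independent of $k$. Differentiating the formulas of the pulse in $(z,\zeta)$ multiplies the above bounds by such a power and by a constant depending on $k$. The constant is absorbed by taking $N_0$ large.
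\end{proof}

We fix such $C_0$ and $k$. A state \emph{lies on} the pulse $(z,\zeta)$ if, up to the sign of $w$, it is the state of that pulse at a time with $0<\theta<1$, and if in addition
\begin{equation}\label{eq:ends}
V_j=\chi\ \text{ for all $j$, in case }\theta\notin[1/3,2/3].
\end{equation}
If $a$ is an integer point and all $\zeta_j=1$, then \eqref{eq:ends} holds along the whole pulse.

\begin{lemma}\label{lem:polynomial}
There is a polynomial $\sP$ on the space of states whose zero set consists of the states with $\chi\ne0$ that lie on a pulse, and of the states with $\chi=m^{(1)}=\dots=m^{(h-1)}=0$. On this set
\begin{equation}\label{eq:freeze}
\chi Z=\sum_{i=1}^{h-1}\big(m^{(i)}\big)^{\bar k/(h-i)}.
\end{equation}
\end{lemma}
\begin{proof}
For a state with $\chi\ne0$ put $z=Y/\chi$. For $l=1,2,3$ consider the following equations.
\begin{itemize}
\item The equations of $\cZ$, for $z$.
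\item The square of the formula for $w$ on the $l$-th third. Since $\varsigma\ell>0$ and the exponent $5$ is odd, it forces $\theta$ to lie in that third.
\item The formulas on the $l$-th third for all coordinates other than $w$ and the $V^{(i)}$.
\item For $l=1,3$, the equations $V_j^{(i)}=\chi^{(i)}$. For $l=2$, the equation $\abs{V_j}^2=\chi^2$ and the formulas for $V_j^{(i)}/V_j$.
\end{itemize}
These are rational in the state, and their denominators do not vanish when $\chi\ne0$ and $z\in\cZ$. Clear the denominators, and let $\sP_l$ be the sum of the squared moduli. A state with $\chi\ne0$ lies on a pulse if and only if $\sP_1\sP_2\sP_3=0$. Let $\sP$ be the sum of $\chi^2\sP_1\sP_2\sP_3$ and the square of the difference of the two sides of \eqref{eq:freeze}.
\end{proof}

\section{Construction of the curve}\label{sec:curve}
Define $N_{j+1}:=\lceil(3/2)^{1/K}N_j^{1+\Lambda/K}\rceil$ for $j\ge0$.

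\begin{proposition}\label{prop:curve}
There is a compact set $\cC\subset[0,1]$ with $\abs\cC\ge1-8/N_1$ that has the following property. For every $c$ with $\|c\|_{C^{1,\alpha}}\le1/20$, extended to $[0,2]$ with constant velocity, there is a $C^1$ curve of states parametrized by $t\in[0,1]$, with position $x^*=(t,u,e)$, such that:
\begin{enumerate}[label=(\alph*)]
\item $m,\chi,Y,V$ are registers along $x^*$, and $\sP$ vanishes along the curve;
\item $\dot e=\abs{\dot u}^2/2$, $\abs{\dot u}\le1/2$ and $e(0)=0$, and the modulus of continuity of $\dot u$ does not depend on $c$;
\item there is a task $J_0$ with $I_{J_0}=[0,1]$ and $N(J_0)=N_1$ such that at the two ends $(t,y,e)$ is given by the marks $X^\mp_{J_0}$, the memory is $\mu(J_0)$ and $\mu(J_0^+)$ respectively, and all other coordinates vanish;
\item $y(t)=c(t+e(t))$ for $t\in\cC$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{The Cantor set.} The interval $[0,1]$ is of generation $0$. Given an interval of generation $j$, put $N=N_{j+1}$. Cut the interval alternately into closed \emph{gates} and closed intervals of generation $j+1$, beginning and ending with a gate. Do this so that the gates have length in $[N^{-B},2N^{-B}]$, and the new intervals have length in $[N^{1-B},4N^{1-B}]$ and endpoints in $N^{-3B}\Z$. The gates take up a proportion at most $4/N$.

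Let $\cC$ be the set of points that belong to an interval of every generation. It has the stated measure, and its complement is the union of the gates. Since every interval begins and ends with a gate, a gate of length $\ell$ created at this stage is at distance at least
\begin{equation}\label{eq:gate distance}
N_{j+2}^{-B}\ge C^{-1}\ell^{1+1/B}
\end{equation}
from $\cC$.

\emph{The target.} On a gate of length $\ell$, with affine parameter $\theta\in[0,1]$, put $\omega=\ell^\alpha\theta(1-\theta)$. Put $\omega=0$ on $\cC$. Then $\omega$ is small and is $\alpha$-H\"older with constant $1$. Consider the equation
\[\dot\sigma=1+\omega+\tfrac12\abs{c'(\sigma)}^2\dot\sigma^2,\qquad\sigma(0)=0.\]
Its smaller root $\dot\sigma$ lies in $[1,3/2]$ and is a smooth function of $\omega$ and $\abs{c'(\sigma)}^2$. By Peano's theorem there is a solution $\sigma^*$. The functions $f=c\circ\sigma^*$ and $e^*=\sigma^*-t$ have $C^{1,\alpha}$ norms at most $C$, and
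\[\dot e^*=\tfrac12\vert\dot f\vert^2+\omega.\]
To each endpoint $t$ of an interval of generation $j$ assign the mark $(t,f,e^*,\dot f)$, rounded to the nearest point with coordinates in $N_j^{-3B}\Z$. At the ends of a gate of length $\ell$ the rounding errors are at most $\ell^{5/2}$. Since $\kappa<\alpha$, the pair of marks at the ends of a gate, or of an interval of positive generation, is flat.

\emph{The tasks.} Let $S$ be a word with $N(S)=N_j$. The $N_j$-codes $b$ of a given pair form an arithmetic progression of difference $N_j^{\Lambda-B}$. So the denominators $q_{(S,b)}$ fill $[1.1,1.9]\cdot N_j^{K+\Lambda}$ with relative gaps $O(N_j^{-B})$. Hence one of these codes gives $N(S,b)=N_{j+1}$.

Starting from the one-letter word $S=(N_j^K)$ with $j=0$, we thus attach recursively to each interval of generation $j$ a task $J$ with $N(J)=N_{j+1}$. The tasks of its subintervals are children of $J$. Its gates, from left to right, correspond to an opening move, a number of passing moves, and a closing move.

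\emph{The pulses.} For each gate choose an integer point $a\in\cA$ representing its move. We must find $\varsigma$ such that $z\in\cZ$. By the definition of $e^*$,
\[e_1-e_0=\tfrac12\int\vert\dot f\vert^2+\tfrac16\ell^{1+\alpha}+O(\ell^{5/2}),\]
where integrals are over the gate. The functions $\dot y$ and $\dot f$ are within $C\ell^\alpha$ of a constant, and their integrals differ by $O(\ell^{5/2})$. Therefore
\[\int\abs{\dot y}^2-\int\vert\dot f\vert^2=O(\ell^{1+2\alpha}+\ell^{5/2}).\]
The auxiliary coordinates contribute $O(\ell^3)$ to $\int\abs{\dot u}^2$, and $\int\dot w^2$ is a fixed positive multiple of $\varsigma^2\ell$. So $e(t_1)<e_1$ for $\varsigma=N^{-B}$, and $e(t_1)>e_1$ for $\varsigma=\ell^\kappa$. Taking nonnegative slack variables, which depend continuously on $\varsigma$, we find $z\in\cZ$. On the gate we use the pulse $(z,\zeta)$ with all $\zeta_j=1$.

\emph{Gluing.} Adjacent pulses match to first order, since they share a mark and a memory value. On $\cC$ put $y=f$ and $e=e^*$, and let $w$ and the auxiliary coordinates vanish. On a gate of length $\ell$, the functions $y-f$, $e-e^*$, $w$ and the auxiliary coordinates are $O(\ell^{1+\kappa})$, and their derivatives are $O(\ell^\kappa)$. By \eqref{eq:gate distance} these functions are $C^1$ on $[0,1]$, with derivative zero on $\cC$. The same bounds and Lemma~\ref{lem:pulse}(b) give a uniform modulus of continuity for $\dot u$.

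On the interval of a task $J$ of generation $j$, the memory stays between $\mu(J)$ and $\mu(J^+)$. So it oscillates there by at most $N_{j+1}^{-2K}$, and it extends continuously to $\cC$. If $t\in\cC$ and $t'$ lie in this interval but not in a common subinterval of the next generation, then $\abs{t-t'}\ge N_{j+2}^{-B}$. Hence $m$ has derivative zero on $\cC$.

Properties (a)--(d) now follow, using that $\omega=0$ and $t+e=\sigma^*$ on $\cC$.
\end{proof}

\section{Minimality}\label{sec:minimal}
In this section $C'$ denotes constants that may depend also on $N_0$. No constant depends on $c$ or on the competitor.

\begin{theorem}\label{thm:minimal}
If $s$ is large enough, depending only on $n$, $\alpha$ and $N_0$, then the lift to $\F_{r,s}$ of every curve $x^*$ of Proposition~\ref{prop:curve} is length minimizing.
\end{theorem}

Let $L^*=1+e(1)\le2$ be the length of $x^*$. Let $x:[0,L]\to\R^r$ be a \emph{competitor}: a curve parametrized by arclength, with $L\le L^*$, that has the same initial point and the same iterated integrals of order at most $s$ as $x^*$. We give it the same initial state, so that for $s\ge k$ it has the same final state. We extend it to $\R$ as in Section~\ref{sec:prelim}. Then
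\begin{equation}\label{eq:total gain}
g(0,L)=L^*-L+\tfrac18\abs\cB.
\end{equation}

\subsection{Regular points}
We first note that $\abs\cB$ is as small as we wish if $s$ is large. Indeed, given $\eta>0$, approximate the unit tangent of $x^*$ within $\eta$ on $[-2,2]$ by a polynomial $\Pi(t)$; outside $[0,1]$ the tangent is extended by its values at the ends. By Proposition~\ref{prop:curve}(b), the degree of $\Pi$ can be bounded independently of $c$. For large $s$, the integral $\int\langle\Pi(t),dx\rangle$ has the same value on $x$ and on $x^*$. By \eqref{eq:cone},
\[L^*-2\eta\le L+2\eta-\abs\cB/8,\qquad\text{so that}\qquad\abs\cB\le32\eta.\]

Fix a small number $\beta>0$ with $\beta\ge\abs\cB$, and put $\delta_0:=\beta^{4/\kappa}$. A point $\sigma$ is \emph{regular} if its state is within $\delta_0^k$ of the zero set of $\sP$. Regular points form a closed set, which contains $\R\setminus(0,L)$. Let $E$ be the union of $\cB$ and of the set of points that are not regular.

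\begin{lemma}\label{lem:exceptional}
If $s$ is large and $\beta$ is small, then $\abs E\le C\beta^{1-\kappa/4}$.
\end{lemma}
\begin{proof}
Put $\rho=\beta^{\kappa/4}$. By the Hardy--Littlewood maximal inequality, \eqref{eq:density} holds outside a set of measure $C\beta/\rho$. Along any curve with our initial state, $\sP$ is a combination of iterated integrals of bounded order with bounded coefficients. So Proposition~\ref{prop:propagation} gives $\abs\sP\le C'\rho^A$ at the remaining points of $[0,L]$, for any prescribed $A$.

The states at these points lie in a fixed compact set. By the \L ojasiewicz inequality \cite[Corollary 2.6.7]{BCR}, their distance from the zero set of $\sP$ is at most $C'\abs\sP^{\vartheta}$, for some $\vartheta>0$ depending only on $\sP$ and on the compact set. Choose $A$ so that $\rho^{A\vartheta}\le\beta\delta_0^k$.
\end{proof}

At each regular point we choose a zero of $\sP$ within $\delta_0^k$ of the state. If it has $\chi\ne0$, we say that the point \emph{lies on} the corresponding pulse. All lengths used below are at least $\delta_0$, so the discrepancy $\delta_0^k$ is absorbed in the error terms. When we compare positions, we always replace $w$ by $\abs w$, as Lemma~\ref{lem:chord} permits.

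\begin{lemma}\label{lem:step}
Let $\sigma,\sigma'$ be regular points with $\abs{\sigma-\sigma'}\le\lambda$, where $\delta_0\le\lambda\le1/N_0$. Suppose that $\chi(\sigma)\ge\lambda^{k-10C_0}$. Then $\sigma$ and $\sigma'$ lie on pulses $(z,\zeta)$ and $(z',\zeta')$ with
\[\abs{z-z'}+\abs{\zeta-\zeta'}\le\lambda^{7C_0}.\]
If $\sigma\le\sigma'$, then $g(\sigma,\sigma')\le C\lambda^{1+\kappa}$.
\end{lemma}
\begin{proof}
The point $\sigma$ lies on a pulse $(z,\zeta)$; denote its coordinates by $\chi_z$ and $V_{z,\zeta}$. Since $\chi_z\le N^{-(B+2)k}$, we have $N^B\le1/\lambda$. By Lemma~\ref{lem:pulse}(c), the time $t(\sigma)$ is at distance at least $C^{-1}N^2\lambda$ from the ends of the pulse. So $t'=t(\sigma')$ is inside the pulse, and $\chi_z(t')\ge\chi(\sigma)/2$.

Apply \eqref{eq:taylor} both to the competitor and to the pulse. This gives
\begin{gather*}
\chi(\sigma')=\chi_z(t')+O(\lambda^k),\qquad Y(\sigma')=z\chi_z(t')+O(\lambda^k),\\
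V(\sigma')=V_{z,\zeta}(t')+O(\lambda^k).
\end{gather*}
Hence $\chi(\sigma')\ge\chi(\sigma)/3$, and $\sigma'$ lies on a pulse $(z',\zeta')$. Dividing the last two relations by the first, and using Lemma~\ref{lem:pulse}(d), we get
\[\abs{z'-z}\le CN^{C_0}\lambda^{10C_0},\qquad\abs{\zeta'-\zeta}\le CN^{2C_0}\lambda^{10C_0}.\]
This proves the first claim. By Lemma~\ref{lem:pulse}(d) again, $x(\sigma)$ and $x(\sigma')$ are within $\lambda^2$ of the positions of the pulse $(z,\zeta)$ at the corresponding times. The bound on the gain follows from Lemmas \ref{lem:pulse}(b) and \ref{lem:chord}.
\end{proof}

For an interval $I$ of times put $\nu(I):=\abs{\{\sigma\in E:t(\sigma)\in I\}}$.

\begin{lemma}\label{lem:order}
Let $\nu(I)<\delta$. Every subinterval of $I$ of length $\delta$ contains the time of a regular point. If $\sigma<\sigma'$ have times in $I$ at distance at least $3\delta$ from its ends, then
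\[t([\sigma,\sigma'])\subset[t(\sigma)-2\delta,t(\sigma')+2\delta],\qquad\sigma'-\sigma\le2(t(\sigma')-t(\sigma))+3\delta.\]
In particular, such points come in the order of their times if these differ by more than $2\delta$.
\end{lemma}
\begin{proof}
The first claim holds because $t:\R\to\R$ is $1$-Lipschitz and onto. While it is in $I$, the time decreases in total by less than $\delta$. So it cannot leave $I$ between $\sigma$ and $\sigma'$, and the remaining claims follow from \eqref{eq:forward}.
\end{proof}

\subsection{Reading the moves of a competitor}
For a mark $X=(t_X,y,e,v)$, let $\Gamma_X(t)$ be the straight line in $\R^r$ with velocity $\bn((v,0))$ that passes through $(t_X,(y,0),e)$ at time $t_X$.

\begin{definition}
A regular point $\sigma$ is a \emph{$d$-anchor} for a mark $X$ and a number $\mu$ if
\begin{gather*}
\abs{t(\sigma)-t_X}\le2d,\qquad\abs{x(\sigma)-\Gamma_X(t(\sigma))}\le C_1d^{1+\kappa},\\
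\abs{m(\sigma)-\mu}\le d^h,\qquad\abs{\chi(\sigma)}\le d^k.
\end{gather*}
Here $C_1$ is a fixed large multiple of the constant of Lemma~\ref{lem:pulse}(b).

A \emph{framed task} is a task $J$, which is either $J_0$ or a child of some task, together with a number $d_J$ and two points $\sigma^-<\sigma^+$. These must be $d_J$-anchors for $(X^-_J,\mu(J))$ and $(X^+_J,\mu(J^+))$ respectively, with $t(\sigma^-)\le t^-_J$ and $t(\sigma^+)\ge t^+_J$. We write $g(J):=g(\sigma^-,\sigma^+)$.

Let $\hat I_J$ be the $4\abs{I_J}$-neighborhood of $I_J$, and put $\delta_J:=\delta_0+\nu(\hat I_J)$. The framed task is \emph{clean} if
\[\delta_J\le M(J)^{-B-6}\qquad\text{and}\qquad d_J\le M(J)^{-B-5/2}.\]
\end{definition}

Fix a clean task $J$, and write $M=M(J)$, $\delta=\delta_J$ and
\[d:=\delta^{1-3/B}\le M^{-B-5/2}.\]
The numbers $\delta$, $d$ and $d_J$ are much smaller than $\abs{I_J}$, and $\delta$ is much smaller than $d$. We apply Lemma~\ref{lem:order} with $I=\hat I_J$. A regular point $\sigma\in[\sigma^-,\sigma^+]$ is \emph{visible} if $\chi(\sigma)\ge M^{-B\bar k}=M^{-(B+2)k}$. Anchors of size $d$ or $d_J$ satisfy
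\begin{equation}\label{eq:quiet}
\abs\chi\le M^{-(B+5/2)k},
\end{equation}
so they are not visible.

\begin{lemma}\label{lem:decode}
Let $\sigma$ be visible. There are a move of a task $J^*$ with $N(J^*)\le2M$, with data $X,X',\mu,\mu'$ and times $t_0<t_1$, and regular points $\sigma_0<\sigma<\sigma_1$, such that:
\begin{enumerate}[label=(\alph*)]
\item $\sigma_0$ and $\sigma_1$ are $d$-anchors for $(X,\mu)$ and $(X',\mu')$, with $t(\sigma_0)\ge t_0+d$ and $t(\sigma_1)\le t_1-d$;
\item every regular point of $[\sigma_0,\sigma]$ that satisfies \eqref{eq:quiet} has $\abs{m-\mu}\le d^h$;
\item $g(\sigma_0,\sigma_1)\le C\delta^{1+\kappa}+C\delta_0^\kappa(t_1-t_0)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The point $\sigma$ lies on a pulse $(z,\zeta)$ with $N\le3M/2$. In particular $N\le\delta^{-1/B}/2$. Call \emph{core} the set of times of this pulse at distance at least $d/2$ from its ends. Let
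\[U:=\{t:\chi_z(t)\ge\tfrac14M^{-B\bar k}\}.\]
This is an interval that contains the middle third of the pulse. By Lemma~\ref{lem:pulse}(c), it contains the $2\delta$-neighborhood of $t(\sigma)$, and its distance from the ends is at least $C^{-1}M^{-B-2}$, which is much larger than $d$.

\emph{The competitor follows one pulse.} Let $T$ be the intersection of the core with the $3\abs{I_J}$-neighborhood of $I_J$. We claim that every regular point with time in $T$ lies on a pulse whose parameters are within $\delta^{6C_0}$ of $(z,\zeta)$.

By Lemma~\ref{lem:order}, such a point is joined to $\sigma$ by a chain of at most $C/\delta$ regular points with times in $T$, in which consecutive points are at distance at most $7\delta$. Suppose that the claim holds at one point of the chain. The ends of its pulse are within $\delta^{5C_0}$ of those of $(z,\zeta)$. So by Lemma~\ref{lem:pulse}(c), at this point
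\begin{equation}\label{eq:core}
\chi\ge C^{-1}N^{-2k}d^{k+2}\ge C^{-1}\delta^{k+2-k/B}\ge(7\delta)^{k-10C_0}.
\end{equation}
By Lemma~\ref{lem:step}, the parameters change by at most $(7\delta)^{7C_0}$ at the next point. Summing these changes proves the claim.

It follows that at the regular points with time in $T$, the value of $\chi$ is within a factor $2$ of $\chi_z$. By \eqref{eq:quiet}, the interval $U$ contains neither $t(\sigma^-)$ nor $t(\sigma^+)$. Since it meets the interval between these two times, it is contained in it. Hence the whole pulse lies in the $3\abs{I_J}$-neighborhood of $I_J$, and $T$ is the whole core.

\emph{The parameters are almost integers.} Take regular points with times in the core, near the two ends of the pulse. By \eqref{eq:ends}, the pulse of the first has $\zeta_j=1$, and the pulse of the second has $\zeta_je^{2\pi\mathrm ia_j}=1$. So $a$ is within $C\delta^{6C_0}$ of an integer point $\hat a$. By Lemma~\ref{lem:pulse}(d), each inequality $F(a)\ge0$ in the definition of $\cA$ gives $F(\hat a)>-1$, and hence $F(\hat a)\ge0$. Thus $\hat a\in\cA$ represents a move of a task $J^*$ with $N(J^*)\le2M$. Its data are within $\delta^{4C_0}$ of the data of all the pulses met in the core.

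\emph{The anchors.} Choose regular points $\sigma_0$ and $\sigma_1$ with times in $[t_0+d,t_0+d+\delta]$ and $[t_1-d-\delta,t_1-d]$. Then $\sigma_0<\sigma<\sigma_1$, and all of $[\sigma_0,\sigma_1]$ has times in the core. Statement (a) follows from Lemma~\ref{lem:pulse}(a)--(c), because the memory is constant on the outer thirds of a pulse and $C_0\ge h$.

A point as in (b) has time at most $t(\sigma)+2\delta$ and outside $U$. So its time is to the left of $U$, in the first third of the pulse. By Lemma~\ref{lem:pulse}(d), this gives (b).

\emph{The gain.} Subdivide $[\sigma_0,\sigma_1]$ as follows: from each subdivision point, go to the first regular point that is at least $\delta_0$ further, or to $\sigma_1$ if that comes earlier. There are at most $C(t_1-t_0)/\delta_0$ pieces. The $i$-th piece has length at most $\lambda_i=\delta_0+b_i\le\delta$, where $b_i$ is the measure of its intersection with $E$. By \eqref{eq:core} and Lemma~\ref{lem:step}, its gain is at most $C\lambda_i^{1+\kappa}$. Since $\sum b_i\le\delta$, summing gives (c).
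\end{proof}

\begin{lemma}\label{lem:drift}
Let $\sigma'\le\sigma''$ be regular points of $[\sigma^-,\sigma^+]$ such that $[\sigma',\sigma'']$ contains no visible point. Then $\abs{m(\sigma'')-m(\sigma')}\le\tau(J)/2$.
\end{lemma}
\begin{proof}
The coordinate $Z$ is bounded. So at the regular points of $[\sigma',\sigma'']$, the identity \eqref{eq:freeze} gives $\abs{m^{(i)}}\le CM^{-B(h-i)}$ for $1\le i<h$. Every point of the interval is within $\delta\le M^{-B}$ of such a point. By \eqref{eq:taylor} applied to $m^{(1)}$, on the whole interval
\[\abs{m^{(1)}}\le CM^{-B(h-1)}=CM^{2B-2K}\le CN(J)^{4B-2\Lambda}q_J^{-2}.\]
The interval has length at most $2$, and the claim follows.
\end{proof}

\begin{proposition}[Recursive estimate]\label{prop:recursion}
A clean task $J$ has finitely many framed children $J_1,\dots,J_l$, with disjoint time intervals and with $d_{J_i}=d$, such that
\begin{equation}\label{eq:recursion}
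g(J)\le\sum_{J_i\text{ clean}}g(J_i)+Cd_J^{1+\kappa}+C'\delta^{1+\kappa/2}+C\delta_0^\kappa\Big|I_J\setminus\bigcup_iI_{J_i}\Big|.
\end{equation}
Moreover $l\,d^{1+\kappa}\le C'\delta^{1+\kappa/2}$.
\end{proposition}
\begin{proof}
We move along $[\sigma^-,\sigma^+]$, keeping track of a current anchor $\bar\sigma$ and a current word $\bar J$. At first these are $\sigma^-$ and $J$; later $\bar J$ will be a child of $J$. In both cases \eqref{eq:cf} gives $\abs{\mu(\bar J)-\mu(J^+)}\ge1/(4q_J^2)$, which is much larger than $\tau(J)$. The memory errors of the anchors are at most $M^{-Bh}\le\tau(J)/4$.

By Lemma~\ref{lem:drift} there is a visible point in $[\bar\sigma,\sigma^+]$. Apply Lemma~\ref{lem:decode} to the first one. The value $\mu$ of the source of the resulting move satisfies
\[\abs{\mu-\mu(\bar J)}\le\tau(J).\]
This follows from Lemma~\ref{lem:drift} on $[\bar\sigma,\sigma_0]$ if $\sigma_0\ge\bar\sigma$, and from Lemma~\ref{lem:decode}(b) otherwise. By Lemma~\ref{lem:separation}, the move is a move of $J$. It is an opening if $\bar J=J$, and it has source $\bar J^+$ if $\bar J$ is a child.

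Comparing times and using Lemma~\ref{lem:order}, we get $\bar\sigma<\sigma_0<\sigma_1<\sigma^+$. If $\bar J$ is a child, it is framed by $\bar\sigma$ and $\sigma_0$. If the move is a closing, we stop. Otherwise we continue, with the anchor $\sigma_1$ and the target of the move. Each move advances the time within $I_J$ by at least $N^{-B}$, where $N=N(J)$, so the process stops.

We have divided $[\sigma^-,\sigma^+]$ into an initial piece, $l+1$ moves, $l$ framed children and a final piece. We first bound $l$. We have $l\le\abs{I_J}N^{B-1}$. For $J=J_0$ this is at most $C'$. For other tasks it is at most $CN$ by \eqref{eq:growth}. Since $N\le4M$, in all cases
\[l+1\le C'\delta^{-1/B}.\]

The initial piece joins two anchors for the mark $X^-_J$, so by Lemma~\ref{lem:chord} its gain is at most $C(d+d_J)^{1+\kappa}$. The same holds for the final piece. The moves are estimated by Lemma~\ref{lem:decode}(c).

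It remains to consider a child $J_i$ that is not clean. Since $\delta_{J_i}\le\delta\le d$, we have $d\ge M(J_i)^{-B-6}$. By \eqref{eq:growth}, $M(J_i)\le CN^{(1+1/B)^2}$, so $d\ge C^{-1}N^{-B-9}$. Therefore
\[\abs{I_{J_i}}\le4N^{1-B}\le Cd^{1-10/B}.\]
The pair of $J_i$ is flat. So Lemma~\ref{lem:chord}, with the slope of $X^-_{J_i}$, gives
\[g(J_i)\le C(\abs{I_{J_i}}+d)^{1+\kappa}\le C\delta^{(1+\kappa)(1-13/B)}.\]
Both claims follow, because $(1+\kappa)(1-13/B)-1/B\ge1+\kappa/2$.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem~\ref{thm:minimal}]
By Proposition~\ref{prop:curve}(c), the task $J_0$ is framed by $0$ and $L$, with $d_{J_0}=\delta_0$. By Lemma~\ref{lem:exceptional} it is clean if $\beta$ is small. Applying Proposition~\ref{prop:recursion} repeatedly, we obtain a tree of clean tasks. It is finite, since their time intervals are nested or disjoint, shrink by a factor at least $4$ in each generation, and have length at least $\delta_0$.

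Sum \eqref{eq:recursion} over the tree. The terms $d_J^{1+\kappa}$ are controlled by the parent of $J$, by the last statement of the proposition. The sets $I_J\setminus\bigcup_iI_{J_i}$ are disjoint. Hence
\[g(0,L)\le C'\delta_0^\kappa+C'\sum_J\delta_J^{1+\kappa/2}.\]

Group the tasks according to the dyadic size of $\abs{I_J}$. There are at most $C\log(1/\delta_0)$ groups. Within a group the intervals $I_J$ are disjoint. So there are at most $1/\delta_0$ of them, and the intervals $\hat I_J$ have bounded overlap. Each group therefore contributes at most $C\delta_0^{\kappa/2}+C\abs E^{1+\kappa/2}$ to the sum. By \eqref{eq:total gain} and Lemma~\ref{lem:exceptional},
\begin{equation}\label{eq:final}
L^*-L+\tfrac18\abs\cB\le C'\beta^{1+\kappa/8}\log(1/\beta).
\end{equation}

The constant $C'$ and the required smallness of $\beta$ depend only on the finitely many iterated integrals used in Lemma~\ref{lem:exceptional}. They do not change when $s$ is increased further. So we may take $s$ so large that $\abs\cB$ is below the required threshold, and that the right side of \eqref{eq:final} is less than $\beta/8$ whenever $0<\beta\le\abs\cB$.

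If $\abs\cB>0$, the choice $\beta=\abs\cB$ gives $L>L^*$, contrary to the assumption. So $\abs\cB=0$, and letting $\beta\to0$ gives $L\ge L^*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
Choose $N_0$ so large that $9/N_1<\eps$. The rank $r$ does not depend on this choice. Apply Proposition~\ref{prop:curve} to $c/20$. Lift $x^*$ to $\F_{r,s}$, starting at a point above $x^*(0)$, and parametrize the lift by its arclength $t+e(t)$. By Theorem~\ref{thm:minimal} we get a $C^1$ geodesic of length at least $1$, which we restrict to $[0,1]$.

Let $\pi$ be the abelianization followed by the linear map $x\mapsto20y$. By Proposition~\ref{prop:curve}(d), we have $\pi\circ\gamma=c$ outside the image of the gates. Since the speed of $x^*$ is at most $9/8$, this image has measure at most $9/N_1$.
\end{proof}

\section{The characterization and its sharpness}\label{sec:sharp}
\subsection{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:rough}}
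We use the following form of \cite[Theorems 1 and 2]{LZ}. Let $\gamma$ be a geodesic in a compact part of a sub-Riemannian manifold on which the step is at most $s$, where $s\ge2$. Then, in local coordinates and on compact subintervals,
\begin{equation}\label{eq:LZ}
\|\dot\gamma(\cdot+b)-\dot\gamma\|_{L^1}\le C_\gamma\abs b^{1/s}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:universal} shows, after rescaling $\pi$, that (iii) implies (i). Clearly (i) implies (ii).

To prove that (ii) implies (iii), it suffices to approximate $f=\pi\circ\gamma$. Its derivative satisfies \eqref{eq:LZ} too. Put
\[o_j(\sigma):=2^j\int_{\abs b\le2^{-j}}\abs{f'(\sigma+b)-f'(\sigma)}\,db.\]
On compact subintervals of $(0,1)$, the integral of $o_j$ is $O(2^{-j/s})$, with a constant depending on $f$. So for almost every $\sigma$ the sequence $2^{j/(2s)}o_j(\sigma)$ is bounded for large $j$. Choose a compact set $F\subset(0,1)$ of measure greater than $1-\eps$ on which $f'$ and this sequence are uniformly bounded. For $\sigma,\sigma'\in F$ we then have
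\begin{gather*}
\abs{f'(\sigma')-f'(\sigma)}\le C_F\abs{\sigma'-\sigma}^{1/(2s)},\\
\abs{f(\sigma')-f(\sigma)-f'(\sigma)(\sigma'-\sigma)}\le C_F\abs{\sigma'-\sigma}^{1+1/(2s)}.
\end{gather*}
By Whitney's extension theorem \cite[Chapter VI]{St}, the restriction $f|_F$ extends to a curve of class $C^{1,1/(2s)}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rough}]
Let $0<\alpha'<\alpha$ and $\lambda_j=2^{j!}$. Let $c$ be a primitive of
\[c'(\sigma)=\sum_j\lambda_j^{-\alpha'}\cos(\lambda_j\sigma).\]
This lacunary series is $\alpha'$-H\"older. We claim that it is not $\alpha$-H\"older on any set $A$ of positive measure. Otherwise let $\sigma_0\in A$ be a density point of $A$. On $[\sigma_0,\sigma_0+2\pi/\lambda_j]$, the sum of the terms other than the $j$-th oscillates by $o(\lambda_j^{-\alpha'})$. So $\cos(\lambda_j\sigma)$ would be within $o(1)$ of a constant on a proportion $1-o(1)$ of a full period, which is impossible.

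Theorem~\ref{thm:universal} gives a $C^1$ geodesic $\gamma$ and a homomorphism $\pi$ with $\pi\circ\gamma=c$ on a compact set $F$ of measure greater than $1-\eps$. Almost everywhere on $F$, the function $c'$ is a fixed linear function of the control. This proves (a).

A measurable function that is approximately differentiable on a set of positive measure is Lipschitz on a subset of positive measure \cite[3.1.8]{Fed}. So (b) follows from (a).

For (c), suppose that $A=F\cap\gamma^{-1}(\Sigma)$ has positive measure. At the density points of $A$, the velocity of $\gamma$ is tangent to $\Sigma$. So the control there is, up to sign, the normalized projection to the abelianization of a tangent field of $\Sigma$. It is therefore $\alpha$-H\"older on a subset of positive measure, contradicting (a).
\end{proof}

\subsection{On sharpness of Theorem~\ref{thm:universal}}
\begin{proposition}
In Theorem~\ref{thm:universal} one cannot take $\eps=0$. The pair $(\F_{r,s},\pi)$ cannot be chosen independently of $\eps$, and for fixed $\eps<1$ the step must tend to infinity as $\alpha\to0$.
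\end{proposition}
\begin{proof}
Take a curve $c$ that is nowhere analytic. By Sussmann's theorem \cite{Sus}, a Carnot geodesic is analytic on an open dense set of times. So $\pi\circ\gamma$ cannot coincide with $c$ on all of $[0,1]$.

Suppose that one pair $(\F_{r,s},\pi)$ served for all $\eps$. Translating the geodesics by elements of $\ker\pi$, we may keep them in a compact set. As $\eps\to0$, a subsequence converges to a geodesic $\gamma$ with $\pi\circ\gamma=c$, which we have just excluded.

Finally, the proof of Theorem~\ref{thm:main} shows that in step $s$ the derivative of $\pi\circ\gamma$ is $1/(2s)$-H\"older outside sets of arbitrarily small measure. If $\alpha<1/(2s)$, the proof of Corollary~\ref{cor:rough} provides a $C^{1,\alpha}$ curve whose derivative is not $1/(2s)$-H\"older on any set of positive measure. Such a curve coincides with $\pi\circ\gamma$ only on a null set.
\end{proof}

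\end{document}
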